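\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{conjecture}{Conjecture}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\coker}{coker}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\PP{\mathbf{P}}
\def\EE{\mathbf{E}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cR{\mathcal{R}}
\def\cO{\mathcal{O}}
\def\cN{\mathcal{N}}
\def\cV{\mathcal{V}}
\def\fX{\mathfrak{X}}
\def\fY{\mathfrak{Y}}
\def\fC{\mathfrak{C}}
\def\fS{\mathfrak{S}}
\def\fU{\mathfrak{U}}
\def\V{\mathsf{V}}

\title{The uniform bound for rational points is linear in the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This note takes up a question left open by Caporaso, Harris and Mazur. Let $N(g)$ be the least integer such that, over each number field $K$, only finitely many $K$-isomorphism classes of curves of genus $g\ge2$ have more than $N(g)$ rational points. In \cite{CHM2,CHM3} it is shown that $N(g)$ is finite if the Strong Lang Conjecture is true, while the examples in \cite{CHM1} give lower bounds linear in $g$. Does $N(g)/g$ stay bounded? In \cite{CHM3} this is asked for the number $\nu(g)\le N(g)$ that counts points up to automorphisms of the curve.

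We show that the growth is linear. For one explicit absolute constant $c$ we prove the following.
\begin{itemize}
\item A non-isotrivial curve of genus $g\ge 2$ over $\C(t)$ has at most $cg$ rational points (Theorem~\ref{ff}).
\item If $n\ge cg$, \emph{every} subvariety of $M_{g,n}$ of positive dimension is of general type (Theorem~\ref{moduli}).
\item The Weak Lang (Bombieri--Lang) Conjecture implies $N(g)\le cg$ (Theorem~\ref{arith}).
\item On a minimal complex surface $S$ of general type, the canonical degrees of all the rational and elliptic curves add up to at most $cK_S^2$ (Theorem~\ref{surf}).
\end{itemize}
The first, second and fourth statements are unconditional. All four have the correct order of magnitude.

The bounds for rational points in \cite{DGH,Ku} depend on the Mordell--Weil rank, and that of \cite{Ca} on the number of singular fibers. In characteristic $p$ there is no uniform bound at all \cite{CUV}. Proofs of the Bombieri--Lang conjecture have just been announced by OpenAI \cite{OAI} and by Alp\"oge and a collaborator (see \cite{GHX,Tu}); granting either, the third statement is unconditional too. According to \cite{GHX,RD}, the manuscript \cite{OAI} also proves Lang's geometric conjecture and the Strong Lang Conjecture. This makes $N(g)$ finite, and makes the set of curves in the fourth statement finite. But the passage to $N(g)$, by fiber powers and Noetherian induction, gives no control of the dependence on $g$.

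The idea of attacking Lang's conjectures with jets of Witt vectors is due to OpenAI. As described in \cite{GHX}, their estimates on Witt jets place each exceptional curve in a hypersurface of bounded degree. We know \cite{OAI} only through such accounts and use no result from it, but some of our lemmas may well have counterparts there. The jets themselves go back to Greenberg \cite{Gr} and Buium \cite{Bu}. Our count of sections follows Green--Griffiths, Demailly and Cadorel \cite{GG,De,Cad}, and our zero estimate is modeled on Roth's lemma \cite{Ro}. What we add is uniformity. The constants depend neither on the genus nor on the dimension of the base, and all the sections of a family are counted at once, on a single fiber.

The main argument occupies Sections~\ref{key} and~\ref{main}, and surfaces are treated in Section~\ref{surfaces}. The proofs of two lemmas are left to the appendices.

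\section{Witt Jets}\label{jets}

Let $k$ be the least integer with $H_k:=1+\frac12+\dots+\frac1k\ge480$, and put
$$\theta=\frac1{2k+1},\qquad \delta=\frac{\theta}{30},\qquad c_0=(512/\delta)^{2^k},\qquad c=6c_0.$$
We have made no effort to keep these small. We write $x_+=\max(x,0)$.

Let $F$ be an algebraically closed field of characteristic $p$. For an $F$-algebra $R$, let $W(R)$ be the ring of Witt vectors $(r_0,\dots,r_k)$, with Teichm\"uller lift $[r]$ and shift $\V$, and put $W=W(F)$. If $r_i$ is given degree $p^i$, then the $j$-th component of a sum is homogeneous of degree $p^j$, and that of a product is homogeneous of degree $p^j$ in each factor. We call this the \emph{isobaric property}. Gothic letters denote smooth $W$-schemes, and the corresponding roman letters their special fibers. The pullback of a sheaf $\cV$ by the $j$-th power of the absolute Frobenius is written $\cV^{(j)}$.

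\begin{itemize}
\item ({\bf The jet algebra}) The Greenberg transform $G(\fX)$ is the $F$-scheme representing $R\mapsto\fX(W(R))$. Let $x=(x^1,\dots,x^d)$ be \'etale coordinates on an open $\fU\subset\fX$. Since $W(R)\to R$ has nilpotent kernel, $G(\fU)=U\times\mathbf A^{dk}$, the new coordinates being the Witt components $x_1,\dots,x_k$ of $x$. So the functions on $G(\fX)$ form a sheaf $\cA=\cA(\fX)$ on $X$ which is locally $\cO_X[x_1,\dots,x_k]$. For a function $z$ on $\fU$, Taylor's formula applied to $x+\V^j[\,\cdot\,]$ gives
\begin{equation}\label{tri}
z_j=\sum_i\Big(\frac{\partial z}{\partial x^i}\Big)^{p^j}x^i_j+(\text{a polynomial over $\cO_U$ in }x_1,\dots,x_{j-1}).
\end{equation}

\item ({\bf The weight}) Give $x_j$ weight $jp^j$, and let $\cA_m$ be the sheaf of polynomials of weight at most $m$. This does not depend on $x$. Indeed, if $R=\bigcup R_m$ is a filtered $F$-algebra, the vectors with $r_j\in R_{jp^j}$ for all $j$ form a subalgebra $W^\flat(R)$, by the isobaric property and the rule $\V^i[r]\,\V^j[s]=\V^{i+j}[r^{p^j}s^{p^i}]$. It is a nilpotent extension of $R_0$. Take $R=\cO_U[x_1,\dots,x_k]$. As $x$ is \'etale, the universal point of $\fU(W(R))$ lies in $\fU(W^\flat(R))$, so every $z_j$ has weight at most $jp^j$.

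Order monomials lexicographically by their degrees in $x_k,\dots,x_1$. By \eqref{tri} this filters the vector bundle $\cA_m$ with quotients
\begin{equation}\label{gr}
\bigotimes_{j=1}^k\Sym^{l_j}\Omega_X^{(j)},\qquad \sum jp^jl_j\le m.
\end{equation}
On a curve these are powers $\omega_X^a$ with $0\le a\le m$.

\item ({\bf The index}) Let $a\in\fX(W)$, and choose coordinates $y$ vanishing at $a$. Expand a local section $P$ of $\cA$ in $F[[y_0]][y_1,\dots,y_k]$, give $y_j$ degree $p^j$, and let $\ind_aP$ be the least degree of a monomial that occurs. The index is additive in products. If $z$ vanishes at $a$, it lies in the ideal $(y)$, so $\ind_a z_j\ge p^j$ by the isobaric property. Hence the index does not depend on $y$, and it cannot drop on restriction to a smooth subscheme through $a$.

\item ({\bf Families}) Let $f:\fX\to\fY$ be a morphism and $B\to Y$ a map from a smooth projective curve. Assume that $S=X\times_YB$ is integral and that $f$ is smooth over the generic point of $B$. Let $\cR$ be a sheaf of filtered domains on $B$ with $\cR_0=\cO_B$, and let $\beta$ be a point of $\fY$ with values in $W^\flat(\cR)$ lifting $B\to Y$. This is the same as a filtered homomorphism $\cA(\fY)|_B\to\cR$. Writing $\cR_\bullet=\bigoplus_m\cR_m$ for Rees algebras, we form on $S$ the graded algebra
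$$\cB=\cA_\bullet(\fX)\otimes_{\cA_\bullet(\fY)}\cR_\bullet.$$
Where $f$ is smooth, with fiber coordinates $y$, this is the polynomial algebra over $\cO_S\otimes\cR_\bullet$ in $y_1,\dots,y_k$, with $y_j$ in degree $jp^j$.

Let $F'$ be an algebraic closure of the fraction field of $\cR$. Then $\beta$ gives a point of $\fY(W(F'))$, and we write $\fX_\beta$ for the fiber of $f$ over it. A section of $\cB_m$ that is nonzero at the generic point of $S$ gives a nonzero section of $\cA_m(\fX_\beta)$.
\end{itemize}

We need three lemmas. The first forces a large index.

\begin{lemma}\label{index}
In the last situation, suppose that each $\cR_w$ is filtered by line bundles of degree at most $w\mu$, where $\mu\ge0$. Let $\sigma$ be a section of $f$ whose conormal bundle $\cN$, pulled back to $B$, is a subsheaf of a sum of copies of a line bundle of degree $h$. Let $M$ be a line bundle on $S$, and $P$ a generically nonzero section of $\cB_m\otimes M^{-1}$. Then the index $I$ of $P$ at the point $\sigma(\beta)$ of $\fX_\beta$ satisfies
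$$\deg_B\sigma^*M\le hI+\mu m.$$
\end{lemma}

\begin{proof}
The map $f$ is smooth along $\sigma$, and we take local equations $y$ of $\sigma(\fY)$ as fiber coordinates. Let $J^i\subset\cB$ be the ideal generated by the monomials in $y_0,\dots,y_k$ of index at least $i$. As above, it does not depend on $y$, and $P$ lies in $J^I$ but not in $J^{I+1}$.

The quotient $J^I/J^{I+1}$ is a sheaf on $B$, locally free over $\cR_\bullet$ on the monomials of index $I$. By \eqref{tri}, a change of $y$ acts on $y_j$, modulo higher index, by the transition matrix of $\cN^{(j)}$, plus terms in $y_0,\dots,y_{j-1}$ with coefficients in $\cR_\bullet$. So the degree $m$ part of $J^I/J^{I+1}$ is filtered by bundles
$$\cR_w\otimes\bigotimes_{j=0}^k\Sym^{l_j}\cN^{(j)},\qquad w\le m,\quad\sum p^jl_j=I.$$
The leading term of $P$ maps $\sigma^*M$ nontrivially to one of these. A line bundle admitting such a map has degree at most $\mu m+hI$.
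\end{proof}

The second says that a large index is rare. It is the source of the linear dependence on $g$.

\begin{lemma}[Zero estimate]\label{zero}
Suppose $p\ge c_0$. Let $\fC$ be a smooth projective curve of genus $g\ge2$ over $W$, let $L$ be a line bundle of degree $\ge0$ on $C$, and let $P$ be a nonzero section of $\cA_m\otimes L^{-1}$, with $m\ge1$. Then the points $a\in\fC(W)$ with $\ind_aP\ge\delta m$ have at most $c_0(2g-2)$ distinct reductions in $C(F)$.
\end{lemma}

The third produces sections. For a class $N$ with $N^2>0$ on a smooth projective surface, put
$$\|L\|^2=2(L\cdot N)^2/N^2-L^2.$$
By the Hodge index theorem this is a Euclidean norm on numerical classes, with $\|N\|^2=N^2$ and $|L\cdot L'|\le\|L\|\,\|L'\|$.

\begin{lemma}\label{count}
Let $N$ be an ample $\Q$-divisor on a smooth projective surface over $F$. Let $L_0,L_1,L_2,M$ be divisors of norm at most $20\|N\|$, with $\|L_1+L_2-N\|\le\|N\|/12$. For each $m$ let $\cB_m$ be a vector bundle filtered by the line bundles
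$$l_0L_0+a_1L_1+a_2L_2,\qquad a_i=\sum_{j=1}^kp^jl_{ij},$$
one for each solution of $l_0+\sum_{i,j}jp^jl_{ij}=m$ in nonnegative integers. Then for $m\gg0$ and $b=\lfloor\theta m\rfloor$, the bundle $\cB_m(-bM)$ has a nonzero section.
\end{lemma}

Lemmas~\ref{zero} and~\ref{count} are proved in Appendices 1 and 2.

\section{A Uniform Height Inequality}\label{key}

By a \emph{fibration of genus $g$} we mean a map $S\to B$ from a smooth complex projective surface onto a smooth curve, with connected fibers of genus $g\ge2$, on which $\omega=K_{S/B}$ is relatively nef. The \emph{height} of a section is $h(\sigma)=\omega\cdot\sigma(B)$.

\begin{proposition}\label{basic}
Let $f:X\to Y$ be a proper flat morphism of smooth complex varieties. Let $B\to Y$ be a map from a smooth projective curve such that $S=X\times_YB\to B$ is a fibration of genus $g$. Let $\mu_B$ be the largest slope of a subbundle of $\Omega_Y|_B$. Then among any sections of $f$ with distinct restrictions to $B$, at most $c_0(2g-2)$ satisfy
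$$h(\sigma)>c_0\,(\mu_B)_+.$$
\end{proposition}

\noindent{\bf Remarks:}
\begin{enumerate}
\item Nothing depends on the dimension of $Y$ or on the singular fibers.
\item The sections are defined on $Y$, and not only on $B$. This is what allows us to measure them against $\Omega_Y$ in place of $K_B$, which may be far larger.
\end{enumerate}

\noindent The proof takes up the rest of this section. Fix finitely many sections $\sigma_1,\dots,\sigma_n$, distinct on $B$ and satisfying the displayed inequality.

\subsection{Preparation over $\C$}
Replace $B$ by a cover of large degree, unramified over the singular fibers. Then $S$ remains a fibration, and $\mu_B$ and the heights are multiplied by the degree. So we may assume there is an effective divisor $A$ on $B$ with
\begin{equation}\label{A}
\deg A>(\mu_B)_+,\qquad h(\sigma_i)\ge c_0\deg A\quad\text{for all }i.
\end{equation}
All quotients of $T_Y|_B(A)$ have positive degree, so this bundle is ample \cite{Ha}. We also write $A$ for its pullback to $S$.

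Let $\tilde S\to S$ be a sequence of blow-ups on which the zero scheme of $K_B\to\Omega_S$ becomes a divisor $E$. The ideal of this zero scheme is the first Fitting ideal of $\Omega_{S/B}$. The pullback of $\Omega_S$ to $\tilde S$ is an extension of $\omega-E$ by $K_B+E$. Hence
$$\omega\cdot E-E^2=c_2(S)-(2g-2)\deg K_B=12\chi-\omega^2,$$
where $\chi$ is the degree of the direct image of $\omega$. Now $\omega$ is nef \cite{Be}, and Xiao's slope inequality \cite{Xi} gives $\omega^2\ge(4-4/g)\chi\ge2\chi$. Since $E$ is effective and vertical, we get
$$0\le\omega\cdot E\le5\omega^2,\qquad 0\le-E^2\le5\omega^2.$$
The class $N_0=\omega+A$ is nef, with $N_0^2=\omega^2+2\,\omega\cdot A>0$. In the norm it defines,
$$\|A\|^2\le N_0^2,\qquad\|\omega\|^2\le2N_0^2,\qquad\|E\|^2\le55N_0^2.$$
Therefore the divisors
$$L_0=A,\qquad L_1=A+E,\qquad L_2=\omega-E,\qquad M=\omega$$
satisfy the numerical hypotheses of Lemma~\ref{count} for any ample $N$ close enough to $N_0=L_1+L_2$. Fix such an $N$.

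\subsection{Reduction modulo $p$}
All these data are defined over a finitely generated ring, which we may take to be smooth over $\Z$. After localizing it, we may assume that the smoothness, flatness, ampleness and distinctness conditions above hold in every fiber. For arbitrarily large $p$ the ring maps to $F=\overline{\mathbf F}_p$, and by smoothness the map lifts to $W$. We obtain $f:\fX\to\fY$ with sections $\sigma_i$. From now on $X,Y,B,S,\tilde S$ denote the special fibers.

For some $\eta>0$, the twist of $T_Y|_B(A)$ by a $\Q$-divisor of degree $-\eta$ was ample over $\C$, and we may assume that it still is. Then for $j\ge1$ every quotient line bundle of $(T_Y|_B(A))^{(j)}$ has degree at least $\eta p$. Take $p\ge c_0$ with $\eta p>2g(B)$. By Serre duality,
\begin{equation}\label{van}
T_Y^{(j)}|_B(eA)\ \text{ is globally generated and has }H^1=0\qquad(j\ge1,\ e\ge p^j).
\end{equation}

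Since $S$ is a smooth surface, the image of the tangent line of $B$ and the image of $df$ together span $T_Y$ at each point of $S$. For a tangent vector to $Y$, spanning in this way along a whole fiber is an open condition. It is automatic except at the finitely many singular fibers. So by \eqref{van} we can choose sections $\xi_j$ of $T_Y^{(j)}|_B(p^jA)$, for $1\le j\le k$, such that
\begin{equation}\label{onto}
(df^{(j)},\xi_j):\ T_X^{(j)}\oplus\cO(-p^jA)\longrightarrow T_Y^{(j)}\quad\text{is surjective on }S.
\end{equation}

\subsection{The point $\beta$}
Let $u_1,\dots,u_k$ be indeterminates. For a monomial $u^l$ put $w(l)=\sum jp^jl_j$ and $a(l)=\sum p^jl_j$, and set
$$\cR_m=\bigoplus_{w(l)\le m}\cO_B\big((m-w(l)+a(l))A\big)\,u^l\ \subset\ F(B)[u_1,\dots,u_k].$$
Thus $\cR_\bullet$ is the symmetric algebra on $\cO(A)$, in degree $1$, and the $\cO(p^jA)u_j$, in degrees $jp^j$. The hypothesis on $\cR$ in Lemma~\ref{index} holds with $\mu=\deg A$.

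We construct $\beta\in\fY(W^\flat(\cR))$ one Witt component at a time, the $j$-th involving only $u_1,\dots,u_j$. Suppose the components below the $j$-th have been found. Since $\fY$ is smooth, the choices of a $j$-th component involving only $u_1,\dots,u_{j-1}$ form a torsor on $B$ under a direct sum of bundles
$$T_Y^{(j)}|_B\big((jp^j-w(l)+a(l))A\big),\qquad w(l)\le jp^j.$$
Here $a(l)\ge w(l)/j$, so the multiple of $A$ is at least $p^j$. By \eqref{van} the torsor has a section. Choose one and add $\xi_ju_j$ to it.

\subsection{The auxiliary section}
Let $\cB$ be the algebra attached to $\beta$ in Section~\ref{jets}. Choose coordinates $x$ on $\fX$ and $t$ on $\fY$, and trivialize $\cO(A)$ locally, rescaling the $u_j$ accordingly. Locally $\cB$ is generated over $\cO_S$ by a generator $\lambda$ of $\cR_1$ and by the $x_j$ and $u_j$. The relations are homogeneous, and equate the Witt components of $f^*t$ with those of $\beta^*t$. By \eqref{tri}, those of level $j$ read
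$$df^{(j)}(x_j)-\xi_ju_j=(\text{polynomials in $\lambda$ and the variables of lower level}).$$
By \eqref{onto} they allow us to eliminate all but two of the variables of level $j$. So $\cB$ is locally a polynomial algebra in $\lambda$ and two variables of each level. Modulo polynomials in $\lambda$ and the lower variables, those of level $j$ transform as a frame of the rank two bundle
$$\cV_j=\coker\big(\Omega_Y^{(j)}\longrightarrow\Omega_X^{(j)}\oplus\cO(p^jA)\big)$$
on $S$.

The map $\cO(p^jA)\to\cV_j$ has cokernel $\Omega_{S/B}^{(j)}$. Comparing Fitting ideals, we see that on $\tilde S$ it vanishes exactly along $p^jE$. Also $\det\cV_j=p^j(\omega+A)$. Hence the pullback of $\cV_j$ is an extension of $p^jL_2$ by $p^jL_1$, and the pullback of $\cB_m$ has the filtration required in Lemma~\ref{count}. For $m\gg0$ we obtain a nonzero section
$$P\in H^0(\tilde S,\cB_m(-b\omega))=H^0(S,\cB_m(-b\omega)),\qquad b=\lfloor\theta m\rfloor.$$

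\subsection{Conclusion}
The conormal bundle of $\sigma_i$ has degree $h(\sigma_i)$ on $B$. So Lemma~\ref{index} and (\ref{A}) give, for $m$ large,
$$\ind_{\sigma_i(\beta)}P\ \ge\ b-\frac{m\deg A}{h(\sigma_i)}\ \ge\ b-\frac m{c_0}\ \ge\ \delta m.$$
Now $\fC=\fX_\beta$ is a smooth projective curve of genus $g$ over $W(F')$, and $P$ gives a nonzero section of $\cA_m(\fC)\otimes\omega_C^{-b}$. The points $\sigma_i(\beta)$ have distinct reductions. By Lemma~\ref{zero}, $n\le c_0(2g-2)$. This proves Proposition~\ref{basic}.\qed

\section{The linear bounds, given Proposition~\ref{basic}}\label{main}

We first recall how heights control moduli.

\begin{lemma}\label{theta}
There is an ample $\Q$-divisor $\Theta$ on $\overline M_{g,1}$ with the following property. For any section $\sigma$ of a fibration of genus $g$, the degree of $\Theta$ on the associated map $B\to\overline M_{g,1}$ is at most $h(\sigma)$.
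\end{lemma}

\begin{proof}
The dualizing class $\psi$ of $\overline M_{g,1}\to\overline M_g$ is relatively ample, and $\kappa$ is ample on $\overline M_g$ \cite{CH}. So $\psi+r\kappa$ is ample for some $r>0$.

Make a base change $B'\to B$, of degree $e$, over which the relatively minimal model $S'$ is semistable. Let $\omega'$ be its relative canonical class and $h'$ the height of the section. The degrees of $\psi$ and $\kappa$ on $B$ are $h'/e$ and $\omega'^2/e$. The Hodge index theorem, applied to $\omega'-(2g-2)\sigma$, gives $\omega'^2\le4g(g-1)h'$.

The surface $S\times_BB'$ is smooth along the section, so it has a resolution that is unchanged there. This resolution maps to $S'$ by contracting vertical curves, whence $h'\le e\,h(\sigma)$. Take $\Theta=(\psi+r\kappa)/(1+4rg(g-1))$.
\end{proof}

\begin{theorem}\label{ff}
Let $S\to B$ be a fibration of genus $g$ over a curve of genus $q$. All but at most $cg$ of its sections satisfy $h(\sigma)\le c\,(2q-2)_+$. In particular, if $q\le1$, a non-isotrivial curve of genus $g\ge2$ over $\C(B)$ has at most $cg$ rational points.
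\end{theorem}

\begin{proof}
Take $Y=B$ in Proposition~\ref{basic}. If the fibration is not isotrivial, all sections have positive height by Lemma~\ref{theta}.
\end{proof}

For bases of higher dimension we need suitable curves.

\begin{lemma}\label{curves}
Let $Y$ be a smooth projective variety of dimension $d\ge1$, not of general type, with an ample divisor $H$. Let $Y^\circ$ be an open set with complement of codimension at least $2$, let $U$ be a dense open set, and let $X\to Y^\circ$ be a flat morphism with $X$ smooth. For every $\epsilon>0$ there is a nonconstant map $B\to Y^\circ$ from a smooth projective curve, meeting $U$, such that $X\times_YB$ is smooth and
$$K_Y\cdot B\le\epsilon\,H\cdot B,\qquad\mu_B\le\epsilon\,H\cdot B.$$
\end{lemma}

\begin{proof}
If $Y$ is uniruled, take a general deformation of a free rational curve. It stays in $Y^\circ$ \cite[II.3.7]{Ko}, and $T_Y|_B$ is nef. The evaluation map of the family of deformations is smooth, so $X\times_YB$ is smooth by generic smoothness.

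Otherwise $K_Y$ is pseudoeffective \cite{BDPP}. For rational $t>0$ the divisor $K_Y+tH$ is big, and by \cite{BCHM} it has an ample model $Y\dashrightarrow Y_t$. This map is a birational contraction, so its inverse identifies the complement of a set of codimension at least $2$ in $Y_t$ with an open subset of $Y^\circ$.

Let $B$ be a general complete intersection curve of a large multiple $r$ of the ample divisor on $Y_t$. It lies in that open set, and $X\times_YB$ is smooth by Bertini's theorem. Since $Y_t$ is normal and not uniruled, Miyaoka's generic semipositivity theorem \cite{Mi1} says that $\Omega_Y|_B$ is nef. Thus $\mu_B\le K_Y\cdot B$.

Put $v_t=\vol(K_Y+tH)$. Then $(K_Y+tH)\cdot B=r^{d-1}v_t$. The Khovanskii--Teissier inequality, on a common resolution, gives $H\cdot B\ge r^{d-1}(H^d)^{1/d}v_t^{(d-1)/d}$. Hence
$$K_Y\cdot B\le(v_t/H^d)^{1/d}\,H\cdot B.$$
As $t\to0$ we have $v_t\to\vol(K_Y)=0$.
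\end{proof}

\begin{theorem}\label{moduli}
If $g\ge2$ and $n\ge cg$, every irreducible subvariety of $M_{g,n}$ of positive dimension is of general type.
\end{theorem}

\begin{proof}
A nontrivial automorphism of a curve of genus $g$ fixes at most $2g+2$ points, so $M_{g,n'}$ is a fine moduli space for $n'\ge2g+3$. Let $Y$ be a smooth projective model of the subvariety, and $H$ an ample divisor on $Y$. A dense open $U\subset Y$ embeds in $M_{g,n}$, and carries a smooth family of curves with disjoint sections $\sigma_1,\dots,\sigma_n$. We may assume that these sections define morphisms $q_i:Y\to\overline M_{g,1}$.

Take the minimal regular model of the family at the generic point of each divisor in $Y\setminus U$, and spread it out. This extends the family to a proper flat map $f:X\to Y^\circ$, where $Y\setminus Y^\circ$ has codimension at least $2$, $X$ is smooth, $K_{X/Y^\circ}$ is relatively nef, and the $\sigma_i$ are sections of $f$.

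Let $I$ be a set of $2g+3$ indices, and $Z$ a component of a general fiber of $(q_i)_{i\in I}$. The map $M_{g,2g+3}\to(M_{g,1})^{2g+3}$ is quasi-finite, so $Z\cap U$ maps to a point of the fine moduli space $M_{g,2g+3}$. The family is therefore constant over $Z\cap U$, with fiber $C$, say. The $n$ sections map $Z\cap U$ injectively to $C^n$. So $Z$ dominates $C^{\dim Z}$, and is a point or of general type.

It follows that $K_Y+r\sum_{i\in I}q_i^*\Theta$ is big for $r\gg0$. There are only finitely many sets $I$. So after shrinking $U$ we can find $r,\eta>0$ such that
\begin{equation}\label{big}
K_Y\cdot B+r\sum_{i\in I}q_i^*\Theta\cdot B\ \ge\ \eta\,H\cdot B
\end{equation}
for every $I$ and every curve $B$ meeting $U$.

Now suppose that $Y$ is not of general type, and take $B$ from Lemma~\ref{curves}. Since $n\ge c_0(2g-2)+2g+3$, Proposition~\ref{basic} provides a set $I$ with $h(\sigma_i)\le c_0\epsilon\,H\cdot B$ for all $i\in I$. By Lemma~\ref{theta}, the left side of \eqref{big} is then at most $\epsilon\,(1+r(2g+3)c_0)\,H\cdot B$. For small $\epsilon$ this is a contradiction.
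\end{proof}

Our one arithmetic input is the following statement, whose announced proofs were mentioned in the introduction.

\begin{conjecture}[Weak Lang]
On a variety of general type and positive dimension over a number field $K$, the $K$-rational points are not Zariski dense.
\end{conjecture}

\begin{theorem}\label{arith}
Assume the Weak Lang Conjecture. For every number field $K$ and every $g\ge2$, only finitely many $K$-isomorphism classes of curves of genus $g$ over $K$ have $cg$ or more $K$-rational points. In particular $N(g)\le cg$.
\end{theorem}

\begin{proof}
Let $n=cg$. Each component of the Zariski closure of $M_{g,n}(K)$ is geometrically irreducible and has a dense set of $K$-points. By Theorem~\ref{moduli} it is a point. So $M_{g,n}(K)$ is finite. A curve over $K$ with at least $n$ rational points gives an element of this set. Since the moduli space is fine, that element determines the curve up to isomorphism over $K$.
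\end{proof}

\section{Curves on Surfaces of General Type}\label{surfaces}

The same three lemmas apply to a surface with no given fibration. Write $g(\Gamma)$ for the geometric genus of an irreducible curve $\Gamma$.

\begin{theorem}\label{surf}
Let $S$ be a minimal complex surface of general type. Then
$$\sum_\Gamma K_S\cdot\Gamma\ \le\ cK_S^2,$$
the sum being over all irreducible curves with $K_S\cdot\Gamma>c\,(2g(\Gamma)-2)_+$.
\end{theorem}

\begin{proof}
Fix finitely many such curves $\Gamma_i$, with normalizations $\nu_i:B_i\to S$. By \cite{Bo}, the system $|5K_S|$ is free, and embeds the complement of the $(-2)$-curves. On that complement $\Omega_S(10K_S)$ is generated by the sections $s\,ds'-s'\,ds$ with $s,s'\in H^0(5K_S)$. This has two consequences.

First, $\nu_i^*\Omega_S(10K_S)$ is generically generated by its sections. Dualizing and using $\Omega_S\cong T_S(K_S)$, we get an injection
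\begin{equation}\label{inj}
\nu_i^*\Omega_S\hookrightarrow\nu_i^*\cO(11K_S)^{\oplus2}.
\end{equation}

Second, a general section of $\Omega_S(10K_S)$ has isolated zeros off the $(-2)$-curves. On a blow-up its zero scheme becomes a divisor $E$ with $K_S\cdot E=0$, and $\Omega_S$ becomes an extension of $L_2=11K_S-E$ by $L_1=E-10K_S$. From $c_2(S)=L_1\cdot L_2$ and Noether's inequality $c_2(S)\le5K_S^2+36$, we get $-E^2\le151K_S^2$. So in the norm defined by $K_S$, both $L_1$ and $L_2$ have norm less than $17\|K_S\|$. Put $L_0=0$ and $M=K_S$. The numerical hypotheses of Lemma~\ref{count} hold for any ample $N$ close enough to $K_S$.

Choose also a general pencil $\phi:S\dashrightarrow\PP^1$ in $|5K_S|$. Its generic member $C$ is smooth, with $2g(C)-2=30K_S^2$, and meets $\bigcup\Gamma_i$ transversally in $5\sum K_S\cdot\Gamma_i$ distinct points.

Reduce all this modulo a large prime as before, obtaining $\fS$ and $\mathfrak B_i\to\fS$ over $W$. By \eqref{gr} and Lemma~\ref{count}, there is a nonzero section $P$ of $\cA_m(\fS)(-bK_S)$ for $m\gg0$. Apply Lemma~\ref{index} to the projection $\fS\times\mathfrak B_i\to\mathfrak B_i$, with $\sigma$ the graph of $\nu_i$, $\cR=\cA(\mathfrak B_i)$, and $\beta$ the tautological point. We may take $\mu=(2g(\Gamma_i)-2)_+$, and $h=11K_S\cdot\Gamma_i$ by \eqref{inj}. So the index $I_i$ of $P$ at the image of a geometric generic point of $G(\mathfrak B_i)$ satisfies $11I_i\ge b-m/c$. Thus $I_i\ge\delta m$ for large $m$.

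Now let $\tau\in\PP^1(W(F'))$ be a geometric generic point of $G(\PP^1)$, and let $\fC$ be the member of the pencil over $\tau$. Away from the base points, $G(\fC)$ is the geometric generic fiber of $G(\fS)\dashrightarrow G(\PP^1)$. So $P$ restricts to a nonzero section of $\cA_m(\fC)(-bK_S|_C)$.

The map $\mathfrak B_i\to\PP^1$ is \'etale over $\tau$. Hence $\tau$ has $5K_S\cdot\Gamma_i$ preimages, each a geometric generic point of $G(\mathfrak B_i)$. Their images in $\fC(W(F'))$, for all $i$, have distinct reductions, and $P|_{\fC}$ has index at least $\delta m$ at each. Lemma~\ref{zero} gives $5\sum K_S\cdot\Gamma_i\le30c_0K_S^2$.
\end{proof}

\noindent{\bf Remarks:}
\begin{enumerate}
\item The sum includes all rational and elliptic curves except the $(-2)$-curves, which have canonical degree zero. For surfaces with $K_S^2>c_2(S)$, the finiteness of these curves is due to Bogomolov \cite{Bog}, and Miyaoka \cite{Mi2} bounded the degree of each one.
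\item On \emph{any} smooth surface of degree $d\ge5$ in $\PP^3$, the rational and elliptic curves have total degree at most $c\,d(d-4)$. For lines, a quadratic bound goes back to Segre \cite{Se}. The $3d^2$ lines on the Fermat surface show that the order of growth cannot be improved.
\end{enumerate}

\section{The size of $N(g)/g$}

Following \cite{CHM3}, define $\nu(g)$ as we defined $N(g)$, but counting orbits of $\mathrm{Aut}_K(C)$ in $C(K)$. Let $\nu_*$ and $\nu^*$ be the lower and upper limits of $\nu(g)/g$. In \cite{CHM3} it is observed that $\nu_*\ge3$, and the first question asked is whether either limit is finite.

A well-known device of Mestre raises the lower bound. For $a_1,\dots,a_{4g+6}\in\Q$, write $\prod(x-a_i)=G^2-R$ with $G$ monic of degree $2g+3$ and $\deg R\le2g+2$. The map $(a_i)\mapsto(G,R)$ is dominant. So for general $a_i$, the curve $y^2=R(x)$ is a general hyperelliptic curve of genus $g$, and the points $(a_i,\pm G(a_i))$ form $4g+6$ orbits.

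Together with Theorem~\ref{arith}, and so under the Weak Lang Conjecture, this gives
$$4g+6\le\nu(g)\le N(g)\le cg,\qquad 4\le\nu_*\le\nu^*\le c.$$
Both limits are therefore finite. Moreover the dimensions $d_{g,n}$ of \cite{CHM3} vanish as soon as $n\ge cg$.

Here are some questions that remain.
\begin{enumerate}
\item Does $N(g)/g$ have a limit? Our $c$ is surely very far from the truth.
\item What is the least $n$ for which all subvarieties of $M_{g,n}$ of positive dimension are of general type? Is it $N(g)+1$?
\item In each dimension, does Lang's exceptional locus lie in a pluricanonical divisor of bounded weight?
\end{enumerate}

\section{Appendix 1: Proof of Lemma~\ref{zero}}

Put $\gamma=2g-2$. Let $\cA^j\subset\cA$ be the subalgebra locally generated by $x_1,\dots,x_j$, for a local coordinate $x$ on $\fC$.

\subsection{What do we prove by induction?}
A \emph{differential of order at most $j$} consists of an integer $m\ge0$, a line bundle $L$ on $C$, and a nonzero map $P:L\to\cA^j_m$. Its index is computed on a local generator of $L$. Its \emph{size} is
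$$s(P)=2m-\frac{\deg L}{\gamma}.$$
By \eqref{gr} we have $\deg L\le m\gamma$, so $s(P)\ge m$. Both size and index are additive in products.

\begin{proposition}\label{roth}
Let $0<\epsilon\le1$ and $p\ge(128/\epsilon)^{2^j}$. Let $P$ be a differential of order at most $j$, and $\Sigma\subset\fC(W)$ a finite set of points with distinct reductions. Then
$$\sum_{a\in\Sigma}\big(\ind_aP-\epsilon\,s(P)\big)_+\ \le\ (128/\epsilon)^{2^j-1}\,\gamma\,s(P).$$
\end{proposition}

Lemma~\ref{zero} follows on taking $j=k$ and $\epsilon=\delta/4$. In that lemma $s(P)\le2m$, so each point of index at least $\delta m$ contributes at least $\delta m/2$ to the sum.

\subsection{How do we differentiate?}
On the additive group of Witt vectors, let $D_i$ be the invariant vector field given by $x\mapsto x+\V^i[\varepsilon]$, with $\varepsilon^2=0$. It is homogeneous of degree $-p^i$ when $x_n$ has degree $p^n$, and
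$$D_ix_n=0\quad(n<i),\qquad D_ix_i=1,\qquad D_ix_{i+1}=-x_i^{p-1}.$$
So the $D_i$ form a basis of the vector fields. For $i<k$, the invariant field $D_i^p$ has degree $-p^{i+1}$ and sends $x_{i+1}$ to $-(p-1)!=1$. Hence $D_i^p=D_{i+1}$.

An \'etale coordinate $x$ on $\fC$ lets us lift $D_0$ to a derivation $D=D_x$ of $\cA$, which preserves each $\cA^j$. It has three properties.
\begin{enumerate}
\item[(a)] \emph{For another coordinate $x'$, we have $D_x=(dx'/dx)\,D_{x'}$.} This follows from Taylor's formula, since $[\varepsilon]^2=0$ and $w\cdot[\varepsilon]=[w_0\varepsilon]$ for every Witt vector $w$.

\item[(b)] \emph{On $\cA^j$, the derivation $D$ raises neither the weight nor the degree in $x_j$, and it lowers the index at any point by at most $1$.} Indeed $Dx_i$ is a polynomial in $x_0,\dots,x_{i-1}$, homogeneous of degree $p^i-1$. For the index, use (a) to take $x$ vanishing at the point.

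\item[(c)] \emph{No irreducible $P\in F(C)[x_1,\dots,x_j]$ divides $DP$.} Otherwise the ideal $(P)$ would be stable under $D$, hence under all the $D^{p^i}=D_i$, hence under every $F$-derivation. But the reduced hypersurface $P=0$ is generically smooth over $F$.
\end{enumerate}

\subsection{Why may we assume that $P$ is irreducible?}
If $j=0$, the index is the order of vanishing at the reduction of $a$. The sum of the indices is at most $-\deg L\le\gamma\,s(P)$, as required.

Let $j\ge1$, and factor $P$ in $F(C)[x_1,\dots,x_j]$. Make each irreducible factor into a differential by taking for $L$ the saturated line subbundle it spans, and for $m$ its exact weight. By Gauss's lemma and the additivity of weights, $P$ is the product of these differentials and one of order $0$.

In Proposition~\ref{roth} the left side is subadditive in $P$ and the right side is additive. Factors of order less than $j$ are covered by induction. So we may assume that $P$ is irreducible, of degree $d\ge1$ in $x_j$. Writing $s=s(P)$, we then have
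\begin{equation}\label{deg}
dp^j\le m\le s.
\end{equation}

\subsection{What is the size of the resultant?}
Choose a local coordinate and a local generator of $L$. Let $R$ be the resultant of $P$ and $DP$ with respect to $x_j$, both being regarded as polynomials of degree $d$. By (c) it is nonzero. By (b) it has weight at most $2dm$.

The resultant is unchanged if a multiple of $P$ is added to $DP$. So rescaling the generator of $L$ by a unit $u$ multiplies it by $u^{2d}$. By \eqref{tri} and (a), the resultant for $x$ is $(dx'/dx)^e$ times the resultant for $x'$, where $e=d^2p^j+d$. Thus $R$ is a global differential
$$R:\ L^{2d}\otimes\omega_C^{-e}\longrightarrow\cA^{j-1}_{2dm},$$
and by \eqref{deg} its size is
\begin{equation}\label{size}
s(R)=2ds+e\le4ds.
\end{equation}

\subsection{What is its index?}
Let $a\in\Sigma$ be a point with $I_a:=\ind_aP>\epsilon s$. Then $I_a>\epsilon p\ge2$, so both $P$ and $DP$ have index at least $I_a/2$.

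Use a coordinate $y$ vanishing at $a$. The Sylvester matrix has one column for each power $y_j^i$ with $0\le i<2d$. All entries of that column have index at least $(I_a/2-ip^j)_+$. The number of columns with $ip^j\le I_a/4$ is at least $\min(2d,\,I_a/(4p^j))$, which is at least $\epsilon d/4$ by \eqref{deg}. Hence
$$\ind_aR\ \ge\ \frac{\epsilon d}{16}\,I_a.$$

Put $\epsilon'=\epsilon^2/128$. By \eqref{size}, $\epsilon's(R)\le\epsilon^2ds/32\le\frac12\ind_aR$. We now apply the proposition to $R$, with $j-1$ and $\epsilon'$; the condition on $p$ is unchanged. Summing over the points with $I_a>\epsilon s$, we find
\begin{align*}
\sum I_a&\le\frac{32}{\epsilon d}\sum\big(\ind_aR-\epsilon's(R)\big)_+\\
&\le\frac{32}{\epsilon d}\,(128/\epsilon)^{2^j-2}\,\gamma\cdot4ds\ =\ (128/\epsilon)^{2^j-1}\gamma s.
\end{align*}
This proves Proposition~\ref{roth}, and with it Lemma~\ref{zero}.\qed

\section{Appendix 2: Proof of Lemma~\ref{count}}

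Put $n=2k+1$ and $a=mH_k/n$. Write each graded piece of $\cB_m(-bM)$ as $D=aN+\Delta$, where
$$\Delta=l_0L_0+(a_1-a)L_1+(a_2-a)L_2+a(L_1+L_2-N)-bM.$$
Then $h^0(\cB_m(-bM))\ge\sum_D\big(\chi(D)-h^2(D)\big)$. In what follows the implied constants are independent of $m$ and $D$.

By Riemann--Roch,
$$2\chi(D)\ge a^2N^2-2a\|N\|\,\|\Delta\|-\|\Delta\|^2-O(m).$$
Let $\Gamma$ be a smooth curve in a multiple of $N$. For any divisor $D'$, restricting successively to $\Gamma$ gives
$$h^0(D')\le\sum_{i\ge0}\big((D'-i\Gamma)\cdot\Gamma+1\big)_+\le\frac{(D'\cdot N)_+^2}{2N^2}+O(|D'\cdot N|+1).$$
Since $-D\cdot N\le\|\Delta\|\,\|N\|$, Serre duality yields $2h^2(D)\le\|\Delta\|^2+O(m)$.

As $m\to\infty$, the points $(l_0/m,\ jp^jl_{ij}/m)$ become equidistributed in the standard simplex with $n$ barycentric coordinates $t_r$. For the uniform measure on this simplex,
$$\EE\Big(\sum c_rt_r\Big)=\frac{\sum c_r}{n},\qquad
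\EE\Big(\Big(\sum c_rt_r\Big)^2\Big)=\frac{(\sum c_r)^2+\sum c_r^2}{n(n+1)}.$$
So in the limit, $a_i/m$ has mean $H_k/n$ and variance at most $\sum j^{-2}/n^2\le2/n^2$, while $l_0/m$ has mean square at most $2/n^2$. Also $b\le m/n$. For large $m$, the root mean square of $\|\Delta\|$ over the graded pieces is therefore at most
$$20\|N\|\cdot\frac{6m}{n}+\frac{a\|N\|}{12}=\Big(\frac{120}{H_k}+\frac1{12}\Big)a\|N\|\le\frac{a\|N\|}{3}.$$
Hence the average of $2(\chi(D)-h^2(D))$ is at least $(1-\frac23-\frac29)a^2N^2-O(m)$, which is positive for $m\gg0$.\qed

\begin{thebibliography}{99}
\small
\bibitem{Be} A. Beauville, L'in\'egalit\'e $p_g\ge2q-4$ pour les surfaces de type g\'en\'eral, Bull. Soc. Math. France 110 (1982).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem{Bog} F. Bogomolov, Families of curves on a surface of general type, Dokl. Akad. Nauk SSSR 236 (1977).
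\bibitem{Bo} E. Bombieri, Canonical models of surfaces of general type, Publ. Math. IH\'ES 42 (1973).
\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013).
\bibitem{Bu} A. Buium, Geometry of $p$-jets, Duke Math. J. 82 (1996).
\bibitem{Cad} B. Cadorel, Generalized algebraic Morse inequalities and Hasse--Schmidt jet differentials, arXiv:2604.19207.
\bibitem{Ca} L. Caporaso, On certain uniformity properties of curves over function fields, Compositio Math. 130 (2002).
\bibitem{CHM1} L. Caporaso, J. Harris and B. Mazur, How many rational points can a curve have?, in \emph{The Moduli Space of Curves}, Progr. Math. 129 (1995).
\bibitem{CHM2} L. Caporaso, J. Harris and B. Mazur, Uniformity of rational points, J. Amer. Math. Soc. 10 (1997).
\bibitem{CHM3} L. Caporaso, J. Harris and B. Mazur, Corrections to \emph{Uniformity of rational points} and further comments, arXiv preprint (2020).
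\bibitem{CUV} R. Concei\c c\~ao, D. Ulmer and J. F. Voloch, Unboundedness of the number of rational points on curves over function fields, arXiv:1204.2001.
\bibitem{CH} M. Cornalba and J. Harris, Divisor classes associated to families of stable varieties, with applications to the moduli space of curves, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
\bibitem{De} J.-P. Demailly, Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture, Pure Appl. Math. Q. 7 (2011).
\bibitem{DGH} V. Dimitrov, Z. Gao and P. Habegger, Uniformity in Mordell--Lang for curves, Ann. of Math. 194 (2021).
\bibitem{GG} M. Green and P. Griffiths, Two applications of algebraic geometry to entire holomorphic mappings, in \emph{The Chern Symposium 1979}, Springer (1980).
\bibitem{Gr} M. Greenberg, Schemata over local rings, Ann. of Math. 73 (1961).
\bibitem{GHX} B. Guo, L. Hou and S.-Y. Xie, Entire curves on surfaces of log general type, arXiv:2612.24584.
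\bibitem{Ha} R. Hartshorne, Ample vector bundles on curves, Nagoya Math. J. 43 (1971).
\bibitem{Ko} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer (1996).
\bibitem{Ku} L. K\"uhne, Equidistribution in families of abelian varieties and uniformity, arXiv:2101.06272.
\bibitem{Mi1} Y. Miyaoka, Deformations of a morphism along a foliation and applications, in \emph{Algebraic Geometry, Bowdoin 1985}, Proc. Sympos. Pure Math. 46 (1987).
\bibitem{Mi2} Y. Miyaoka, The orbibundle Miyaoka--Yau--Sakai inequality and an effective Bogomolov--McQuillan theorem, Publ. RIMS 44 (2008).
\bibitem{OAI} OpenAI, manuscript on Vojta's conjecture (2026); reference [115] of \cite{GHX}.
\bibitem{RD} On rational distance sets in Euclidean space (Erd\H os Problem 212), arXiv:2612.20755, Section 2.
\bibitem{Ro} K. F. Roth, Rational approximations to algebraic numbers, Mathematika 2 (1955).
\bibitem{Se} B. Segre, The maximum number of lines lying on a quartic surface, Quart. J. Math. 14 (1943).
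\bibitem{Tu} G. C. Turcas, On Serre's uniformity question and the Bombieri--Lang conjecture, arXiv:2612.13015.
\bibitem{Xi} G. Xiao, Fibered algebraic surfaces with low slope, Math. Ann. 276 (1987).
\end{thebibliography}

\end{document}
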